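# Compressing projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that, for almost all $n$, the least dimension of a Euclidean space in which $\mathbb RP^n$ immerses is
$$2n-6\alpha(n)+O(\log\log n).$$
The lower bound is Davis's theorem of 1984. Our contribution is the upper bound, which improves Milgram's $2n-\alpha(n)+O(1)$. For all $n$ we show that the immersion dimension of $\mathbb CP^n$ is $4n-2\alpha(n)+O(1+\log\alpha(n))$, and that $\mathbb RP^n$ embeds in dimension $2n-2\alpha(n)+O(1+\log\alpha(n))$.

**AMS Classification** 57R42, 57R40; 55T15, 55S40

**Keywords** Compression, immersion, embedding, projective space, Euler class, Adams filtration

## 1 Introduction

Manifolds, immersions and embeddings are smooth. Homology and cohomology have mod 2 coefficients unless stated otherwise, and logarithms are to base 2. We write $\alpha(n)$ for the number of ones in the binary expansion of $n$, and $\nu(n)$ for the exponent of 2 in $n$. The least $d$ for which $M$ immerses, respectively embeds, in $\mathbb R^d$ is denoted $\operatorname{imm}M$, respectively $\operatorname{emb}M$.

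The compression theorem of Rourke and Sanderson [22] turns normal vector fields on an embedded manifold into an immersion in a lower dimension. In [23] they use it to reprove immersion theory and to approach the embedding problem. These methods end in a question of obstruction theory. For the classical test case, real projective space (see Sanderson [24]), that question has remained open, and the typical size of $2n-\operatorname{imm}\mathbb RP^n$ has been known only up to a factor of six. Our main result removes this factor.

**Immersion Theorem** *There is a constant $C$ such that, for all $n\ge1$,*
$$\operatorname{imm}\mathbb RP^n\le 2n-6\alpha(n+1)+6\log\alpha(n+1)+C.$$

Davis [7] proved that $\mathbb RP^{2(m+\alpha(m)-1)}$ does not immerse in $\mathbb R^{4m-2\alpha(m)}$. The two results meet.

**Corollary** *Let $v(n)$ be the largest value of $\nu(k)$ over positive integers $k$ with $|k-n|\le5\log n$. Then, as $n\to\infty$,*
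$$\operatorname{imm}\mathbb RP^n=2n-6\alpha(n)+O(v(n)).$$
*In particular, for $n$ outside a set of density zero,*
$$\operatorname{imm}\mathbb RP^n=2n-6\alpha(n)+O(\log\log n)=2n-(3+o(1))\log n.$$

Some exceptions are necessary. James [17] showed that, for $n=2^j-1$ and $j\ge4$, there is no immersion of $\mathbb RP^n$ in dimension $2n-2\alpha(n)-2$. The next theorem shows that no $n$ is substantially worse than these, even for embeddings.

**Embedding Theorem** *There is a constant $C$ such that, for all $n\ge1$,*
$$\operatorname{emb}\mathbb RP^n\le 2n-2\alpha(n)+2\log\alpha(n)+C.$$

In the complex case there are no exceptions.

**Complex Immersion Theorem** *There is a constant $C$ such that, for all $n\ge1$,*
$$4n-2\alpha(n)\le\operatorname{imm}\mathbb CP^n\le4n-2\alpha(n)+2\log\alpha(n)+C.$$

The lower bound here is due to Sanderson and Schwarzenberger [25], following Atiyah and Hirzebruch [4].

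The best earlier general upper bounds known to us are Milgram's immersions [20] and the embeddings of Mahowald–Milgram [18] and Steer [26]. They save $\alpha(n)+O(1)$ dimensions from the Whitney bound. Cohen [5] proved that every closed $n$-manifold immerses in dimension $2n-\alpha(n)$. Gitler and Mahowald [11], and Davis and Mahowald [8], developed a method which obtains sharper results for small $\alpha(n)$ by comparing the divisibility of binomial coefficients with the Adams filtrations of obstructions. That comparison is the idea behind our proof. The new step is Theorem 3.1, which makes it in all filtrations at once. We combine this with an argument of Hopkins, Palmieri and Smith [15] on vanishing lines.

Section 2 reduces the three theorems to the vanishing of Euler classes. Section 3 shows that these classes have high Adams filtration, and section 4 gives conditions under which such classes vanish. The immersions are obtained in section 5 and the embeddings in section 6.

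## 2 Euler classes

A vector bundle $\xi$ over a finite complex $X$ has a stable cohomotopy Euler class $e(\xi)\colon X^{-\xi}\to S^0$, induced by the zero section. It is natural, and multiplicative for Whitney sums. If $\dim X<2(\operatorname{rank}\xi-1)$ and $e(\xi)=0$, then $\xi$ has a nowhere zero section [6; section 2]. We regard $e(\xi)$ as an element of $\pi_0$ of the Spanier–Whitehead dual $(X^{-\xi})^\vee$.

Write $[\zeta]=\zeta-\operatorname{rank}\zeta$ for a virtual bundle $\zeta$. If $X$ is a closed $p$-manifold and $L$ is a real line bundle, then by Atiyah duality
$$e(dL)\in\pi_{p-d}\big(X^{[dL-TX]}\big).$$
The zero section map $X^{[dL-TX]}\to\Sigma^jX^{[(d+j)L-TX]}$ carries $e(dL)$ to $e((d+j)L)$.

For $d\ge1$ the class $e(dL)$ vanishes on the double cover defined by $L$. By the transfer it is 2-primary torsion. *We therefore localise all spectra at 2.*

Let $H=H\mathbb F_2$, let $I$ be the fibre of $S^0\to H$, and let $I^s$ be its $s$-th smash power. An element of $\pi_*Z$ has *Adams filtration at least $s$* if it lifts to $I^s\wedge Z$. This property is preserved by maps of spectra.

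**Proposition 2.1** *The following implications hold.*

(a) *Let $X=\mathbb RP^n\times\mathbb RP^n$, and let $L=L_1\otimes L_2$ be the product of the tautological line bundles. If $d>n$ and $(d+1)L$ has a nowhere zero section, then $\mathbb RP^n$ immerses in $\mathbb R^d$.*

(b) *Let $X$ be the space of real lines in the tangent bundle of $\mathbb CP^n$, with tautological bundle $L$. If $d>3n$ and $dL$ has a nowhere zero section, then $\mathbb CP^n$ immerses in $\mathbb R^d$.*

(c) *Let $X$ be the space of unordered pairs $\{\ell_1,\ell_2\}$ of orthogonal lines in $\mathbb R^{n+1}$, and let $L$ have fibre $\ell_1\otimes\ell_2$. If $2d\ge3(n+1)$ and $dL$ has a nowhere zero section, then $\mathbb RP^n$ embeds in $\mathbb R^d$.*

**Proof** Part (a) is the theorem of Adem, Gitler and James [1] on axial maps. Part (b) is the theorem of Haefliger and Hirsch [14] on skew maps.

For (c) we use a standard change of variables; compare [12]. A section gives a map $g$ from orthonormal pairs to $S^{d-1}$ which is symmetric and is odd in each variable. Put
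$$f(a,b)=g\big((a+b)/\sqrt2,\ (a-b)/\sqrt2\big).$$
Then $f$ is even in each variable and $f(b,a)=-f(a,b)$. The space of pairs of distinct lines retracts equivariantly onto the space of orthogonal pairs. So $f$ gives an equivariant map from the deleted square of $\mathbb RP^n$ to $S^{d-1}$, and Haefliger's theorem [13] gives the embedding. □

All three Euler classes come from one source. Put $K=\mathbb CP^m\times\mathbb CP^m$, with the involution interchanging the factors. For an invariant subspace $A\subset K$, put
$$A_J=(A\times S^J)/(\mathbb Z/2),$$
the action on $S^J$ being antipodal. Thus $K_0=K$. The tensor product of the two tautological complex line bundles descends to a line bundle $\gamma$ on $K_J$, the involution acting by interchange of tensor factors.

**Lemma 2.2** *In each case of 2.1 there is a map $X\to K_J$, for some $J$, under which $\gamma$ pulls back to $L\otimes\mathbb C\cong2L$. Here $m=\lfloor n/2\rfloor$ in cases* (a) *and* (c), *and $m=n$ in case* (b).

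**Proof** In (a) use $\mathbb RP^n\subset\mathbb RP^{2m+1}\to\mathbb CP^m$ on each factor. In (c) use the same map, together with an equivariant map to some $S^J$ from the space of ordered orthogonal pairs.

In (b) a point of $X$ is spanned by a nonzero $\phi\in\operatorname{Hom}_{\mathbb C}(\ell,\ell^\perp)$. Send it to $(\bar\ell,\phi(\ell))$, and note that $L\otimes\mathbb C$ has fibre $\operatorname{Hom}_{\mathbb C}(\ell,\phi(\ell))$. □

## 3 Binomial coefficients and Adams filtration

For $1\le D\le2m$ put
$$s(m,D)=\min\Big\{\nu\tbinom Dk : 0\le k\le D,\ k\le m,\ D-k\le m\Big\}.$$
The integral cohomology Euler class of $D\gamma$ over $K$ is $\pm(x+y)^D$, which is divisible by $2^{s(m,D)}$. We need the following counterpart in stable cohomotopy.

**Theorem 3.1** *For every $J\ge0$, the class $e(D\gamma)$ over $K_J$ has Adams filtration at least $s(m,D)$.*

The proof imitates the fact that squaring improves a congruence mod $2^i$ to one mod $2^{i+1}$. To make the induction work we allow the required Adams filtration to vary from cell to cell.

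### Filtered spectra

Filtrations are increasing and finite, and smash products have the convolution filtration. Write $|M|$ for the underlying spectrum of a filtered spectrum $M$.

We use the Beilinson t-structure on complete filtered spectra; see [3]. Its truncations satisfy
$$\operatorname{gr}_i\tau^B_{\ge s}M=\tau_{\ge i+s}\operatorname{gr}_iM,$$
and it is compatible with smash products. Its heart is the symmetric monoidal category of chain complexes of abelian groups. The complex associated to $M$ has terms $\pi_i\operatorname{gr}_iM$, with the connecting maps as differential. The underlying spectrum of a bounded complex is its Eilenberg–MacLane spectrum.

Let $Y$ be a filtered finite spectrum with $Y_i=0$ for $i<0$, and with each $H_*Y_{i-1}\to H_*Y_i$ injective. Define
$$\Gamma^sY=\operatorname{Tot}\big|\tau^B_{\ge s}\big(H^{\wedge(\bullet+1)}\wedge Y\big)\big|.$$
For a trivial filtration this is the familiar décalage of the Adams tower; compare [10]. There are natural maps $\Gamma^{s+1}Y\to\Gamma^sY\to Y^\wedge_2$ and compatible pairings $\Gamma^sY\wedge\Gamma^tY'\to\Gamma^{s+t}(Y\wedge Y')$.

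The injectivity assumption makes the differential zero in each chain complex that arises. Hence $\Gamma^0Y/\Gamma^1Y$ is computed by the cobar complexes of the comodules $H_*\operatorname{gr}_iY$, and
$$\pi_0(\Gamma^0Y/\Gamma^1Y)=\bigoplus_i\operatorname{Ext}^{i,i}_{A_*}(\mathbb F_2,H_*\operatorname{gr}_iY).$$
We call the image $\sum\sigma_i$ of an element of $\pi_0\Gamma^0Y$ its *symbol*. Symbols are natural, and they multiply by the usual commutative pairing of Ext groups. The component $\sigma_0\in H_0Y_0\subset H_0Y$ is the Hurewicz image.

**Lemma 3.2** (a) *If $Y_i=0$ for $i<s$, then $\pi_0\Gamma^0Y$ maps to zero in $\pi_0$ of the cofibre of $I^s\wedge Y\to Y$.*

(b) *Let $Y'\to Y_0$ be a map of finite spectra which is injective on homology, and give $Y''=Y/Y'$ the quotient filtration. Refilter $Y$ by $Y^+_0=Y'$ and $Y^+_{i+1}=Y_i$ for $i\ge0$. An element of $\pi_0\Gamma^0Y$ lifts to $\pi_0\Gamma^0Y^+$ if its image in $\pi_0\Gamma^0Y''$ has symbol zero.*

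**Proof** (a) We may assume $s\ge1$. The cofibre is $\operatorname{Tot}^{s-1}(H^{\wedge(\bullet+1)}\wedge Y)$. Each term of the cosimplicial spectrum defining $\Gamma^0Y$ is $s$-connective. So its $\operatorname{Tot}^{s-1}$ is 1-connective, and the map in question factors through this.

(b) Place $Y'$ in filtration zero. The cofibre sequences $Y'\to Y\to Y''$ and $Y'\to Y^+\to Y^+/Y'$ are short exact on the homology of each graded piece. Thus $\Gamma^0$ takes them to cofibre sequences. Now $Y^+/Y'$ is $Y''$ with its filtration shifted by one, so $\Gamma^0(Y^+/Y')=\Gamma^1Y''$. Therefore $\Gamma^0Y^+$ is the homotopy pullback of
$$\Gamma^0Y\longrightarrow\Gamma^0Y''\longleftarrow\Gamma^1Y''. \qquad\square$$

### Weights

Index the cells of $K$ by pairs $p=(a,b)$ with $0\le a,b\le m$. A *weight for $D$* is a symmetric function $w$ on cells, non-increasing in each variable, which is $\infty$ when $a+b<D$ and is a non-negative integer otherwise. The cells of weight greater than $i$ form an invariant subcomplex $K[w>i]$. Define a filtered spectrum by
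$$Y(D,w)_i=\Big(K_J^{-D\gamma}\big/K[w>i]_J^{-D\gamma}\Big)^\vee.$$

The cellular chain complex of $K_J$ is $C_*(K)\otimes_{\mathbb Z/2}C_*(S^J)$. It splits as a direct sum over the orbits of cells of $K$. Consequently $H_*Y(D,w)_i$ injects into $H^*(K_J)\,U$, where $U$ is the Thom class, and the injectivity assumption above holds.

Suppose that $w,w',w''$ are weights for $D,D',D+D'$, and that
$$w''(p+p')\le w(p)+w'(p')\tag{$*$}$$
whenever $p+p'$ is a cell. Choose a cellular approximation to the diagonal of $\mathbb CP^m$ and use it on both factors of $K$. The resulting map $K\to K\times K$ is equivariant and is equivariantly homotopic to the diagonal. It carries a cell $p''$ into the union of the products $p\times p'$ with $p+p'\le p''$. It therefore induces a filtered map
$$Y(D,w)\wedge Y(D',w')\longrightarrow Y(D+D',w''),$$
which is the cup product on homology.

Say that $w$ is *realised* if some element of $\pi_0\Gamma^0Y(D,w)$ maps to $e(D\gamma)$ in the 2-completion of $\pi^0(K_J^{-D\gamma})$. If $w$ and $w'$ are realised and $(*)$ holds, then $w''$ is realised, by the product.

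**Proof of 3.1** Define a weight for $D$ by
$$w_D(a,b)=\min\Big\{\nu\tbinom Dk:0\le k\le D,\ k\le a,\ D-k\le b\Big\}.$$
Its least value is $s(m,D)$. By 3.2(a) it suffices to show that $w_D$ is realised.

*Step 1: $D=1$.* The bundle $\gamma$ is trivial over the copy of $\mathbb RP^J$ given by the cell $(0,0)$. So $e(\gamma)$ lifts to a map $S^0\to Y(1,w_1)$. All finite weights are zero, so this is a filtered map. Apply $\Gamma^0$ and use $\Gamma^0S^0=(S^0)^\wedge_2$.

*Step 2: doubling.* Suppose that $N=2^l$ and that $w_N$ is realised by $\tilde e$. Put $\lambda=\max(w_{2N}-1,0)$.

For $0\le k\le N$ we have $\nu\binom Nk=\max(l-\nu(k),0)$, with $\nu(0)=\infty$. Since $\nu(k+k')\ge\min(\nu(k),\nu(k'))$, it follows that
$$\lambda(p+p')\le\max\big(w_N(p),w_N(p')\big).\tag{$**$}$$
In particular $(*)$ holds, and $\tilde e^{\,2}$ realises $\lambda$.

Let $K'=K[w_{2N}>0]$. This consists of the cells with $a,b<2N$. Apply 3.2(b) with
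$$Y=Y(2N,\lambda),\qquad Y'=Y(2N,w_{2N})_0,$$
so that $Y^+=Y(2N,w_{2N})$. We must show that the symbol of $\tilde e^{\,2}$ vanishes on restriction to $K'_J$.

Let $\sum\sigma_i$ be the symbol of $\tilde e$. The pairing is commutative and the groups have exponent 2, so the symbol of $\tilde e^{\,2}$ is $\sum\sigma_i^2$.

By $(**)$, the cup product of two classes in $H_*Y(N,w_N)_i$ lies in $H_*Y(2N,\lambda)_i$. For $i>0$ the pairing
$$H_*\operatorname{gr}_i\otimes H_*\operatorname{gr}_i\to H_*\operatorname{gr}_{2i}$$
is therefore zero, and $\sigma_i^2=0$.

Finally $\sigma_0^2=z^{2N}U$, where $z$ is the mod 2 Euler class of $\gamma$. Let $x\in H^2(K)$ come from the generator of the first factor, and let $\operatorname{tr}$ be the transfer for $K\times S^J\to K_J$. Then $z=\operatorname{tr}x$. Indeed, for $J$ large a class in $H^2(K_J)$ is determined by its restrictions to $K$ and to $\mathbb RP^J$, and these agree. Smaller $J$ follow by restriction. The transfer commutes with Steenrod squares, so $z^{2N}=\operatorname{tr}(x^{2N})$. This vanishes on $K'_J$, and so $w_{2N}$ is realised.

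*Step 3: adding digits.* Suppose that $D$ and $D'$ have no binary digit in common, so that $\binom{D+D'}D$ is odd. The identity
$$\binom{D+D'}{k+k'}\binom{k+k'}k\binom{D+D'-k-k'}{D-k}=\binom{D+D'}D\binom Dk\binom{D'}{k'}$$
shows that $w_D,w_{D'},w_{D+D'}$ satisfy $(*)$. Every $D$ is a sum of distinct powers of 2, so every $w_D$ is realised. □

**Lemma 3.3** *If $0\le r\le m$ and $r<2^t$, then $s(m,2m-r)\ge\alpha(m)-t-1$.*

**Proof** Put $D=2m-r$ and $h=\lfloor m/2^t\rfloor$. In the definition of $s(m,D)$, both $k$ and $D-k$ lie between $m-r$ and $m$. Deleting the last $t$ binary digits of either leaves $h$ or $h-1$. So the two numbers have at least $\alpha(h)-1$ ones in common positions, and each of these produces a carry when they are added. By Kummer's theorem,
$$\nu\tbinom Dk\ge\alpha(h)-1\ge\alpha(m)-t-1.\qquad\square$$

## 4 Vanishing lines

The Milnor basis elements $P^s_t$ with $s<t$ have square zero. In order of degree the first four are $Q_0,Q_1,P^1_2,Q_2$, of degrees $1,3,6,7$. Call a spectrum *$P$-acyclic* if its cohomology is acyclic for the differential $P$.

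We use two cases of the vanishing theorem of Anderson and Davis [2]; see also [21]. There is a constant $c$ such that, for every connective spectrum $Z$ of finite type, the Adams $E_2$-term vanishes in stem $q$ and filtration $s$ in either of the following situations:

- $Z$ is $Q_0$-acyclic and $q<2s-c$;
- $Z$ is acyclic for $Q_0$, $Q_1$ and $P^1_2$, and $q<6s-c$.

At the level of homotopy groups the hypothesis on $P^1_2$ can be dropped. This is an instance of the genericity of vanishing lines [15]. We give the argument because we need a constant independent of $Z$.

**Proposition 4.1** *There is a constant $C_0\ge0$ with the following property. Let $Z$ be a connective spectrum of finite type, and let $\theta\in\pi_qZ$ have Adams filtration at least $s$. Then $\theta=0$ in each of these cases:*

(i) *$Z$ is $Q_0$-acyclic and $q<2s-C_0$;*

(ii) *$Z$ is acyclic for $Q_0$ and $Q_1$, and $q<6s-C_0$.*

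**Proof** Case (i) follows from convergence of the Adams spectral sequence.

For (ii), let $F$ be the even-celled finite spectrum $DA(1)$, whose cohomology is the double of $A(1)$ [19; section 4]. On this module $P^1_2$ acts as $Q_1$ does on $A(1)$, so $F$ is $P^1_2$-acyclic.

The coproduct of $P^1_2$ is
$$P^1_2\otimes1+Q_1\otimes Q_1+1\otimes P^1_2,$$
and $Q_1$ is zero on $H^*F$. By the Künneth theorem, the smash product of $F$ with any bounded below spectrum of finite type is $P^1_2$-acyclic. Acyclicity for the primitive elements $Q_0,Q_1$ also passes to smash products.

Put $E=F\wedge F^\vee$, and let $f\colon G\to S^0$ be the fibre of its unit. Then $f\wedge F$ is null. The finite spectra on which some smash power of $f$ is null form a thick subcategory. Since $F$ has nonzero rational homology, the thick subcategory theorem [16] shows that this subcategory contains $S^0$. Fix $N$ with $f^{\wedge N}$ null.

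For $0\le i<N$ put $W_i=E\wedge G^{\wedge i}\wedge Z$. These spectra are acyclic for $Q_0,Q_1,P^1_2$, and they are bounded below independently of $Z$. We may assume $q\ge0$. If $C_0$ is large enough, then $s>N$, and the $E_2$-term of each $W_i$ vanishes in stem $q$ and all filtrations at least $s-N$.

It follows that
$$\pi_q(I^t\wedge W_i)\longrightarrow\pi_q(I^{t-1}\wedge W_i)\quad\text{is zero for }t\ge s-N.\tag{$\dagger$}$$
Indeed, an element on the left has image in $E_1$ which is a $d_1$-boundary. We can therefore alter the element, without changing its image on the right, so that it lifts to $I^{t+1}\wedge W_i$. Repeating this shows that its image has infinite Adams filtration in $I^{t-1}\wedge W_i$. That spectrum is bounded below and of finite type, so the image is zero.

Now suppose that $\theta$ lifts to $I^{s-i}\wedge G^{\wedge i}\wedge Z$, as it does for $i=0$. By $(\dagger)$, the image of this lift in $I^{s-i-1}\wedge G^{\wedge i}\wedge Z$ vanishes after smashing with the unit of $E$. It therefore lifts to $I^{s-i-1}\wedge G^{\wedge(i+1)}\wedge Z$. After $N$ steps $\theta$ factors through $f^{\wedge N}\wedge Z$, and so $\theta=0$. □

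We record the choice of dimension used in all three proofs. Let $\kappa$ be 2 or 6, let $m$ be large, and put $t=\lceil\log(3\alpha(m)+1)\rceil$. Let $r$ be the largest even integer with
$$2r<\kappa(\alpha(m)-t-1)-C_0.$$
Then $r<3\alpha(m)<2^t$, and
$$2r\ge\kappa\alpha(m)-\kappa\log\alpha(m)-O(1).\tag{4.2}$$

If $r\le0$, the corresponding theorem of section 1 follows from Whitney's theorems on enlarging $C$. Bounded values of $m$ are dealt with in the same way. So we assume $r>0$ and put $D=2m-r$. By 3.3,
$$2r<\kappa\,s(m,D)-C_0.\tag{4.3}$$
By 2.2 and 3.1, the class $e((2D+1)L)$ then has Adams filtration at least $s(m,D)$ in each case of 2.1.

Since $r=O(\log m)$, the stable range conditions of section 2 all hold for large $m$.

## 5 Immersions

The Thom spectrum which arises for $\mathbb RP^n$ is not acyclic for $Q_0$ and $Q_1$. However, it becomes so when three cells are collapsed.

Let $V=(\mathbb Z/2)^2$, and let $L_1,L_2,L=L_1\otimes L_2$ be the three nontrivial line bundles over $BV$.

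**Lemma 5.1** *Let $T=BV^{[iL_1+jL_2+dL]}$, where $i\equiv j\equiv d\equiv1\pmod4$. There is a 3-dimensional finite spectrum $R$ and a map $R\to T$ whose cofibre is connective and acyclic for $Q_0$ and $Q_1$.*

**Proof** Write $H^*T=\mathbb F_2[x,y]\,U$, and put
$$w_2=x^2+xy+y^2,\qquad w_3=xy(x+y).$$
Then $Q_0U=0$ and $Q_1U=w_3U$. The $Q_0$-homology of $H^*T$ is spanned by $U$.

To find the $Q_1$-homology, identify $H^*T$ with the ideal $(w_3)\subset\mathbb F_2[x,y]$ by $U\mapsto w_3$. This identification commutes with $Q_1$. The $Q_1$-homology of $\mathbb F_2[x,y]$ has basis $1,x^2,y^2,x^2y^2$.

Restriction to the three lines embeds $\mathbb F_2[x,y]/(w_3)$ in $\mathbb F_2[t]^3$, and is onto in degrees at least 2. As $Q_1t^k=kt^{k+3}$, the $Q_1$-homology of this quotient has basis $1,x^2,y^2,xy,x^2y^2$. By the long exact sequence, the homology of the ideal is spanned by $Q_1(xy)=w_2w_3$. Thus the $Q_1$-homology of $H^*T$ is spanned by $w_2U$.

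The bundle $\rho=L_1\oplus L_2\oplus L$ extends to the oriented bundle over $BA_4$ given by the rotations of a tetrahedron. Its Stiefel–Whitney classes restrict to $w_2,w_3$. With coefficients in $\mathbb Z_{(2)}$ we have $H_1(A_4)=0$ and $H_2(A_4)=\mathbb Z/2$. So a minimal cell structure on $BA_4^{[\rho]}$ has a subcomplex
$$R=S^0\cup e^2\cup e^3,$$
in which $e^3$ is attached to $e^2$ with degree 2. The classes $U$, $w_2U$ and $Sq^1(w_2U)=w_3U$ restrict to a basis of $H^*R$.

Compose the inclusion of $R$ with the transfer $BA_4^{[\rho]}\to BV^{[\rho]}$. The index is odd, so the same three classes still pull back to a basis. Deform this map into the 3-skeleton. Four times a line bundle is stably trivial over a 3-complex, so this skeleton is also the 3-skeleton of $T$. We obtain a map $R\to T$.

The induced map $H^*T\to H^*R$ is onto. The $Q_0$- and $Q_1$-homologies of $H^*R$ are spanned by $U$ and $w_2U$ respectively, so the map induces isomorphisms on both. Its kernel, the cohomology of the cofibre, is therefore acyclic for both. □

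**Proof of the Immersion Theorem** First let $n=2m\equiv2\pmod4$. Choose $r$ and $D$ as in section 4, with $\kappa=6$. Put $d=2D+1$, so that $d\equiv1\pmod4$.

Let $X=\mathbb RP^n\times\mathbb RP^n$. Its tangent bundle is stably $(n+1)(L_1+L_2)$, and $X\to BV$ is $n$-connected. We may therefore regard $e(dL)$ as an element of $\pi_{2r-1}T_d$, where
$$T_d=BV^{[dL-(n+1)(L_1+L_2)]}.$$

Since $-(n+1)\equiv1\pmod4$, Lemma 5.1 applies. The class $e(dL)$ has Adams filtration at least $s(m,D)$. By (4.3) and 4.1(ii), it maps to zero in the cofibre of $R\to T_d$. Hence it comes from $\pi_{2r-1}R$.

The composite $R\to T_d\to\Sigma^4T_{d+4}$ is null, because $R$ has dimension 3 and the target is 4-connective. So $e((d+4)L)=0$. By 2.1(a), $\mathbb RP^n$ immerses in dimension
$$d+3=2n-2r+4.$$
Together with (4.2) this gives the required bound, with $\alpha(n)$ in place of $\alpha(n+1)$.

For general $n$, choose $n'\equiv2\pmod4$ with $n\le n'\le n+3$. Then $\mathbb RP^n\subset\mathbb RP^{n'}$ and $|\alpha(n')-\alpha(n+1)|\le1$. □

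**Proof of the Corollary** Let $n$ be large and write $v=v(n)$. The integers within $5\log n$ of $n$ include no multiple of $2^{v+1}$. They therefore agree in all but their last $v+1$ binary digits, and their values of $\alpha$ differ by at most $v+1$. The length of this interval also gives $\log\alpha(n+1)\le v$. The upper bound now follows from the Immersion Theorem.

For the lower bound put $m=\lfloor n/2\rfloor-\alpha(n)-v-1$. Then $2m$ lies in the interval, so $\alpha(m)\le\alpha(n)+v+1$. Hence $2(m+\alpha(m)-1)\le n$, and Davis's theorem gives
$$\operatorname{imm}\mathbb RP^n>4m-2\alpha(m)\ge2n-6\alpha(n)-6v-8.$$

The number of $n\le x$ with $v(n)>2\log\log x$ is $O(x/\log x)$. Also $\alpha(n)=(\tfrac12+o(1))\log n$ outside a set of density zero. This proves the last assertion. □

**Proof of the Complex Immersion Theorem** The lower bound is in [25]. For the upper bound take $m=n$, $\kappa=2$ and $d=2D+1$. Let $X$ be as in 2.1(b). It is an orientable manifold of dimension $4n-1$, and
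$$e(dL)\in\pi_{2r-2}X^{[dL-TX]}.$$

Put $u=w_1(L)$. The cohomology of this Thom spectrum is free over $H^*\mathbb CP^n$ on the classes $u^iU$, for $0\le i<2n$. Since $d$ is odd,
$$Q_0(u^iU)=(i+1)u^{i+1}U,$$
and $Q_0$ is linear over $H^*\mathbb CP^n$. So the spectrum is $Q_0$-acyclic.

By (4.3) and 4.1(i), $e(dL)=0$. By 2.1(b), $\mathbb CP^n$ immerses in dimension $d=4n-2r+1$. Now use (4.2). □

## 6 Embeddings

**Proof of the Embedding Theorem** It is enough to treat $n=2m+1$, since $\mathbb RP^{2m}\subset\mathbb RP^{2m+1}$. Take $\kappa=2$ and $d=2D+1$.

The manifold $X$ of 2.1(c) has dimension $2n-1$. It is the quotient of the Stiefel manifold of orthonormal pairs by the dihedral group $D_8$ of signed permutations. In particular $X\to BD_8$ is $(n-1)$-connected.

Let $\beta$ be the plane bundle of the standard representation of $D_8$, and let $L'$ be the line bundle given by the sign of the permutation. The equations defining the Stiefel manifold give
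$$TX\oplus\operatorname{Sym}^2\beta\cong(n+1)\beta,\qquad\operatorname{Sym}^2\beta\cong1\oplus L\oplus L'.$$
So we may regard $e(dL)$ as an element of $\pi_{2r}Z$, where
$$Z=BD_8^{[dL-(n+1)\beta+L+L']}.$$

Put $u=w_1(L')$, $y=w_1(L)$ and $w=w_2(\beta)$. We use the standard description
$$H^*BD_8=\mathbb F_2[u,y,w]/(uy),\qquad Q_0w=(u+y)w.$$
As $n$ and $d$ are odd, $Q_0U=uU$. Thus, for $i\ge1$ and $j\ge0$,
$$
\begin{aligned}
Q_0(w^jU)&=\big((j+1)u+jy\big)w^jU,\\
Q_0(u^iw^jU)&=(i+j+1)\,u^{i+1}w^jU,\\
Q_0(y^iw^jU)&=(i+j)\,y^{i+1}w^jU.
\end{aligned}
$$
For each $j$ these formulae pair off the monomial basis. So $Z$ is $Q_0$-acyclic.

By (4.3) and 4.1(i), $e(dL)=0$. By 2.1(c), $\mathbb RP^n$ embeds in dimension $d=2n-2r-1$. The theorem follows from (4.2). □

**Comments**

(1) The Corollary says how far $\mathbb RP^n$ can be compressed. Let $N\ge2n+2$ and $n<d\le N$. An embedding of $\mathbb RP^n$ in $\mathbb R^N$ has $N-d$ independent normal fields exactly when $d\ge\operatorname{imm}\mathbb RP^n$. In that case the multi-compression theorem [22; corollary 4.5] isotopes it to cover an immersion in $\mathbb R^d$.

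(2) For $n\ne1,3,7$, the topological complexity of $\mathbb RP^n$ is $\operatorname{imm}\mathbb RP^n+1$, by Farber, Tabachnikov and Yuzvinsky [9]. So the Corollary determines its asymptotic behaviour too.

(3) The results are asymptotic. The constant in the Immersion Theorem depends on the nilpotence exponent in 4.1, which we have not estimated, and no new immersion in a specific small dimension is claimed.

(4) We do not know whether the coefficient 2 in the Embedding Theorem can be raised to 6 for almost all $n$. Theorem 3.1 supplies enough Adams filtration. What is missing is a substitute for Lemma 5.1 over $BD_8$.
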